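\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{mathptmx}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\lgm}[1]{\langle #1\rangle}

\begin{document}
\title{On Selberg Integrals for Simple Lie Algebras and the Mukhin--Varchenko Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A Selberg integral is evaluated for every simple Lie algebra and every component of multiplicity one in a tensor product of two finite-dimensional irreducible representations or generalized Verma modules. Its value is an explicit product of gamma functions whose exponents are alternating sums over the Weyl group. The Mukhin--Varchenko conjecture follows for these modules. For arbitrary multiplicity the same product gives the determinant of the period matrix. As applications, a gamma function analogue of the Weyl dimension formula is obtained, and the complex Selberg integral of Dotsenko--Fateev and Aomoto is extended to all Lie types.
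\end{abstract}

\section{Introduction}
\noindent
This paper is concerned with the extension of the Selberg integral from $\mathfrak{sl}_2$ to an arbitrary complex simple Lie algebra $\mathfrak{g}.$ Let $\alpha_i,$ $i\in I,$ be the simple roots, let $\lambda,\mu$ be two weights, and let $\beta=\sum k_i\alpha_i$ with integers $k_i\geq0.$ Take $N=\sum k_i$ variables $t_a,$ of which $k_i$ have type $i,$ and write $\alpha(a)=\alpha_i$ if $t_a$ has type $i.$ The master function is
\begin{equation}\label{master}
\Phi(t)\triangleq\prod_{a=1}^N |t_a|^{-(\lambda,\alpha(a))}|1-t_a|^{-(\mu,\alpha(a))}\prod_{a<b}|t_a-t_b|^{(\alpha(a),\alpha(b))}.
\end{equation}
Integrals of $\Phi^s$ give the asymptotics of solutions of the Knizhnik--Zamolodchikov equations \cite{SV}, \cite{Vbook}, and their complex versions are structure constants in conformal field theory \cite{DF}, \cite{FL}, \cite{Yao}. For $\mathfrak{g}=\mathfrak{sl}_2$ they reduce to the Selberg integral.

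Mukhin and Varchenko \cite{MV} attributed the existence of Selberg's formula to the fact that tensor products of $\mathfrak{sl}_2$ modules are multiplicity free. Their conjecture, in the form given in \cite{FW} and \cite{War}, is the following. If the singular vectors of weight $\nu=\lambda+\mu-\beta$ in the tensor product $V_\lambda\otimes V_\mu$ of highest weight modules form a one-dimensional space, then the integral of $\Phi^s$ over a suitable real chain is a product of gamma functions. The conjecture specifies neither the chain nor the product. It was verified in \cite{MV} when $V_\mu$ is the vector representation of $\mathfrak{sl}_n,$ and by Mimachi and Takamuki \cite{MT} for the vector representations of types $B,$ $C,$ $D.$ Tarasov and Varchenko \cite{TV} for $\mathfrak{sl}_3$ and Warnaar \cite{War} for $\mathfrak{sl}_n$ treated the case where $\mu$ is a multiple of the first or last fundamental weight. Their chains are sums of simplices weighted by ratios of sines. In all of these results the weight spaces of $V_\mu$ are one-dimensional. To our knowledge, no general formula has been proposed without this restriction.

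Our main contribution is a proof of the conjecture for every $\mathfrak{g}$ and all finite-dimensional irreducible $V_\lambda,$ $V_\mu,$ and more generally for generalized Verma modules, which include the cases just listed. The chain is specified up to a scalar by explicit linear equations. With the weight function of Schechtman and Varchenko in the integrand, the integral equals the product $\fM(s)$ in \eqref{Mdef}. Without it, the integral equals $\fM(s)$ times a nonzero rational function of $s.$ Both statements come from a determinant formula that holds for any multiplicity. We also evaluate the corresponding integral over $\mathbb{C}^N,$ where no chain has to be chosen.

The method has parallels in the work of Ostrovsky \cite{Ost}, who describes the Selberg and Morris integrals together by means of Barnes beta distributions. The logarithm of the Mellin transform of such a distribution is an alternating sum of log-gamma functions, and for one family of them the transform times a reflected copy of itself is a product of sine functions. Similar features appear here in reverse order. We first relate a matrix of Selberg integrals to a matrix of Morris integrals. This shows that a determinant times its reflected copy is a product of sines, and we recover the gamma factors by separating the poles. We then form an alternating sum, in which the Weyl group takes the place of the subsets in \cite{Ost}.

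Several ingredients are due to other authors. The fact that hypergeometric integrals intertwine the classical and quantum Shapovalov forms goes back to Schechtman and Varchenko \cite{SV}, \cite{Vbook}. Period determinants for generic exponents were computed by Varchenko \cite{Vdet}, and their dependence on a generic highest weight was studied in \cite{TVdiff}. The matrices $K,$ $\tK,$ and $F$ below are familiar in string theory \cite{BDSV}, \cite{MSS}. The cancellation in our alternating sum is modelled on Jantzen's sum formula \cite{Jan}.

The paper is organized as follows. Section 2 collects the known results that we use. Section 3 states the determinant formula and the integral evaluations. Section 4 treats dual representations and the complex integral. All proofs are in Section 5, and Section 6 lists some open questions.

\section{A Review of Period Relations and Shapovalov Forms}
\noindent
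We write the Selberg integral \cite{FW} in the form
\begin{equation}\label{Selberg}
\int\limits_{[0,1]^n}\prod_{a} t_a^{x-1}(1-t_a)^y\prod_{a<b}|t_a-t_b|^{2g}dt=\prod_{j=0}^{n-1}\frac{\Gamma(x+jg)\Gamma(1+y+jg)\Gamma(1+(j+1)g)}{\Gamma(1+x+y+(n+j-1)g)\Gamma(1+g)}.
\end{equation}
More generally, given complex exponents $x_a,$ $y_a,$ $s_{ab}=s_{ba},$ let
\begin{equation}
U(t)\triangleq\prod_{a=1}^N t_a^{x_a}(1-t_a)^{y_a}\prod_{a<b}(t_a-t_b)^{s_{ab}},\qquad z_a\triangleq-x_a-y_a-\sum_{b\neq a}s_{ab}.
\end{equation}
For a nonempty set $S$ of indices put
\begin{equation}
s_S\triangleq\sum_{a<b\in S}s_{ab},\quad x_S\triangleq s_S+\sum_{a\in S}x_a,\quad y_S\triangleq s_S+\sum_{a\in S}y_a,\quad z_S\triangleq s_S+\sum_{a\in S}z_a.
\end{equation}
The space of configurations of distinct points $t_a\neq0,1$ has the normal crossing compactification $\overline{\mathcal{M}}_{0,N+3}.$ Its boundary divisors correspond to the collision of the points of a set $S$ with each other ($|S|\geq2$), with $0,$ with $1,$ or with $\infty.$ The exponents of $U$ along them are $s_S,$ $x_S,$ $y_S,$ $z_S,$ respectively. We identify a function $\omega$ with the form $\omega\,dt_1\cdots dt_N.$ For forms with logarithmic poles on the boundary let
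\begin{equation}\label{Bdef}
B(\omega,\omega')\triangleq\sum_p\frac{\Res_p\omega\,\Res_p\omega'}{e_1(p)\cdots e_N(p)},
\end{equation}
where $p$ runs over the points at which $N$ boundary divisors meet and the $e_j(p)$ are their exponents. The function $B(\omega,\omega')$ is homogeneous of degree $-N$ in the exponents.

To an ordering $u=(u_1,\cdots,u_N)$ of the indices we attach two cycles. The first is the simplex
\begin{equation}
D_u\triangleq\{0<t_{u_1}<\cdots<t_{u_N}<1\}.
\end{equation}
For the second, fix $0<b_1<\cdots<b_N<1$ and $\pi>\vartheta_1>\cdots>\vartheta_N>0.$ On $D_u^*$ the variable $t_{u_k}$ runs upward along the union of the two rays $b_k+\mathbb{R}_+e^{\pm i\vartheta_k}.$ The cycle $D^*_u$ meets $D_u$ transversally at one point and misses the other simplices. On both cycles we use the branch of $U$ that is given on $D_u$ by absolute values. Divergent integrals are defined by analytic continuation in the exponents. For these dual bases the twisted period relations take the following form, see \cite{AK}, \cite{CM}, \cite{Mat}, and, for $\overline{\mathcal{M}}_{0,N+3},$ \cite{BD}, \cite{Miz}.

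\begin{theorem}[Period relations]\label{period}
Let the exponents be generic and $\omega,\omega'$ be logarithmic. Then
\begin{equation}\label{riemann}
\sum_u\int_{D_u}U\omega\;\frac{1}{(2\pi i)^N}\int_{D^*_u}U^{-1}\omega'=B(\omega,\omega').
\end{equation}
If the exponents and the coefficients of $\omega$ are real and the left-hand side converges, then
\begin{equation}\label{klt}
\frac{1}{\pi^N}\int_{\mathbb{C}^N}|U\omega|^2\,d^{2N}t=\sum_u\int_{D_u}U\omega\;\frac{1}{(2\pi i)^N}\int_{D^*_u}U\omega.
\end{equation}
Over the field of rational functions of the exponents, the top twisted de Rham cohomology of the configuration space has dimension $N!.$
\end{theorem}

We will use the logarithmic forms
\begin{gather}
\varphi_u\triangleq\frac{1}{t_{u_1}(t_{u_2}-t_{u_1})\cdots(t_{u_N}-t_{u_{N-1}})},\qquad \varphi^*_u\triangleq\frac{\varphi_u}{1-t_{u_N}},\\
\psi_u\triangleq\prod_{k=1}^N\Bigl(\frac{x_{u_k}}{t_{u_k}}+\sum_{j<k}\frac{s_{u_ju_k}}{t_{u_k}-t_{u_j}}\Bigr).
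\end{gather}
Let $e_a(u,v)=x_a+\sum_b s_{ab},$ the sum being over the $b$ that precede $a$ in both $u$ and $v.$ Define the matrices
\begin{equation}\label{KF}
K(u,v)\triangleq\prod_a e_a(u,v),\quad \tK(u,v)\triangleq\prod_a\frac{\sin\pi e_a(u,v)}{\pi},\quad F(u,v)\triangleq\int_{D_u}U\psi_v.
\end{equation}
We call $F$ the Selberg matrix. It is holomorphic when all the exponents are small and is the identity when they vanish, see Lemma \ref{mainlemma}.

We now turn to $\mathfrak{g}.$ Normalize the scalar product so that $d_\alpha\triangleq(\alpha,\alpha)/2$ equals 1 for short roots. Write $d_i=d_{\alpha_i},$ $\alpha^\vee=\alpha/d_\alpha,$ and $\lambda_i=(\lambda,\alpha_i^\vee).$ Let $\rho$ be the Weyl vector, $w\cdot\lambda=w(\lambda+\rho)-\rho$ the shifted action of the Weyl group $W,$ and $P$ the Kostant partition function. The function $\Phi^s$ corresponds to
\begin{equation}\label{special}
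s_{ab}=s(\alpha(a),\alpha(b)),\quad x_a=-s(\lambda,\alpha(a)),\quad y_a=-s(\mu,\alpha(a)),\quad z_a=-s(\kappa,\alpha(a)),
\end{equation}
where $\kappa\triangleq\beta-2\rho-\lambda-\mu=-\nu-2\rho.$ Throughout the paper $s$ lies in a small neighborhood of zero.

Let $\fF$ be the free algebra on letters $f_i,$ $i\in I,$ and let $\fF_\beta$ be the span of the words that contain $f_i$ exactly $k_i$ times. Reading off the types in an ordering $u$ gives a word $\bu.$ We call a function of $t$ symmetric if it is invariant under permutations of variables of the same type. A matrix $X(u,v)$ that commutes with these permutations acts on $\fF_\beta$ by
\begin{equation}
X\bv=\sum_{\bu}X(\bu,\bv)\,\bu,\qquad X(\bu,\bv)\triangleq\sum_{v\text{ with word }\bv}X(u,v).
\end{equation}
This is its restriction to invariant vectors, so products and transposes are preserved. In the same way, $\psi_\bv$ denotes the sum of the $\psi_v$ with word $\bv.$ We write $F_{\lambda,\mu}(s)$ for $F$ acting on $\fF_\beta$ with the exponents \eqref{special}.

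Put $[n]_i=\sin(\pi sd_in)/\sin(\pi sd_i)$ and $[n]_i!=[1]_i\cdots[n]_i.$ Let $\fJ(s)$ be the ideal of $\fF$ generated by the quantum Serre elements
\begin{equation}
\sum_{k+l=1-(\alpha_j,\alpha_i^\vee)}(-1)^k\frac{f_i^k\,f_j\,f_i^l}{[k]_i!\,[l]_i!},\qquad i\neq j,
\end{equation}
and let $A(s)=\fF/\fJ(s).$ Thus $A(0)$ is the enveloping algebra of $\mathfrak{n}_-,$ and $A(s)$ is its quantum analogue at $q=e^{i\pi s}.$ The space $A_\beta(s)$ has dimension $P(\beta)$ for $s=0$ and for generic $s,$ and therefore for all small $s.$ For each $\beta$ we fix a set of words that is a basis of $A_\beta(0).$ It remains a basis for small $s,$ and the coordinates of any word in it are rational functions of $\cos\pi s.$

Let a word act on a highest weight vector with its leftmost letter applied first. The commutation relations show that, up to nonzero scalars, $K$ and $\tK$ are then the classical and quantum Shapovalov forms of highest weight $\lambda.$ Put
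\begin{equation}
\xi_{\alpha,n}(\lambda)\triangleq s\bigl(nd_\alpha-(\lambda+\rho,\alpha)\bigr).
\end{equation}
Unless stated otherwise, $\alpha$ runs over the positive roots and $n$ over the positive integers.

\begin{theorem}[Shapovalov \cite{Sha}, De Concini--Kac \cite{DCK}]\label{shap}
Let $s$ be small and irrational. The forms $K$ and $\tK$ descend to $A_\beta(0)$ and $A_\beta(s),$ respectively. Up to nonzero factors that do not depend on $\lambda,$ their determinants are
\begin{equation}
\prod_{\alpha,n}\xi_{\alpha,n}(\lambda)^{P(\beta-n\alpha)}\qquad\text{and}\qquad\prod_{\alpha,n}\bigl(\sin\pi\xi_{\alpha,n}(\lambda)\bigr)^{P(\beta-n\alpha)}.
\end{equation}
\end{theorem}

Let $M_\lambda$ be the Verma module. Suppose that $\lambda_i$ is a nonnegative integer for $i$ in a subset $I_0\subset I,$ and let $W_0$ be the group generated by the simple reflections $\sigma_i,$ $i\in I_0.$ The generalized Verma module $V_\lambda$ is the quotient of $M_\lambda$ by its submodules $M_{\sigma_i\cdot\lambda},$ $i\in I_0.$ For $I_0=I$ it is the finite-dimensional irreducible module. The next result can be found in Chapters 3, 6, and 9 of \cite{Hum}.

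\begin{theorem}[Bernstein--Gelfand--Gelfand]\label{bgg}
The module $V_\lambda$ has a resolution whose $j$th term is the direct sum of the submodules $M_{w\cdot\lambda}\subset M_\lambda$ over $w\in W_0$ of length $j,$ and whose differentials are signed sums of inclusions. If no $(\nu+\rho,\alpha^\vee)$ is a negative integer, then $M_\nu$ is projective and its dual $M_\nu^\vee$ is injective in category $\mathcal{O}.$
\end{theorem}

The last result is needed only to show that a certain integral is not zero. The basis in it consists of the characters of the simple modules over the quiver Hecke algebra.

\begin{theorem}[Khovanov--Lauda \cite{KL}, Lauda--Vazirani \cite{LV}]\label{klr}
The dual of $A_\beta(0)$ has a basis of functionals that are nonnegative on words and have the following property. For all $i$ and $n,$ the space of functionals that vanish on the words beginning with $f_i^n$ is spanned by a subset of the basis, and so is the space of those that vanish on the words ending with $f_i^n.$
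\end{theorem}

\section{A New Family of Selberg Integrals}
\noindent
Fix two subsets $I_0,I_1\subset I,$ with Weyl groups $W_0,W_1,$ and assume that
\begin{equation}\label{assume}
\lambda_i\in\mathbb{Z}_{\geq0}\ \ (i\in I_0),\qquad\mu_i\in\mathbb{Z}_{\geq0}\ \ (i\in I_1),\qquad\nu_i\geq0\ \ (i\in I_0\cap I_1).
\end{equation}
The remaining coordinates of $\lambda$ and $\mu$ are arbitrary complex numbers, which we call free. Let $V_\lambda$ and $V_\mu$ be the corresponding generalized Verma modules. The principal case is $I_0=I_1=I,$ in which $\lambda,\mu,\nu$ are dominant integral and the modules are finite-dimensional.

\begin{definition}[Admissible chains]
Let $H(s)$ be the quotient of $A_\beta(s)$ by the span of the words that begin with $f_i^{\lambda_i+1},$ $i\in I_0,$ or end with $f_i^{\mu_i+1},$ $i\in I_1.$ An admissible chain is a linear functional $c$ on $H(s).$ For a symmetric function $h$ put
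\begin{equation}
\int_c h\triangleq\sum_{\bu}c(\bu)\int_{D_u}h(t)\,dt,
\end{equation}
where one ordering $u$ is chosen for each word $\bu.$
\end{definition}

In particular, $\int_c\Phi^s\psi_\bv$ stands for $c(F\bv).$ If $I_0=I_1=I$ and $s<0$ is small, it is given by an absolutely convergent integral, see Lemma \ref{conv}.

\begin{definition}[The gamma product]
For arbitrary weights let
\begin{align}
m(\eta,\zeta;\nu)&\triangleq\sum_{w\in W_0}\sum_{w'\in W_1}(-1)^{w}(-1)^{w'}P(w\cdot\eta+w'\cdot\zeta-\nu),\label{mdef}\\
g_{\alpha,n}(\eta)&\triangleq\frac{\Gamma\bigl(1-s(\eta+\rho,\alpha)+snd_\alpha\bigr)}{\Gamma(1-snd_\alpha)},
\end{align}
and write $m=m(\lambda,\mu;\nu).$ Let $\Lambda_0$ be the set of all pairs $(\alpha,n),$ with the restriction $2n<(\lambda+\rho,\alpha^\vee)$ imposed when $\alpha$ lies in the span of the $\alpha_i,$ $i\in I_0.$ Define $\Lambda_1$ in the same way from $\mu$ and $I_1.$ Then
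\begin{equation}\label{Mdef}
\fM(s)\triangleq\prod_{i\in I}\Gamma(1-sd_i)^{mk_i}\;\frac{\prod\limits_{\Lambda_0}g_{\alpha,n}(\lambda)^{m(\lambda-n\alpha,\mu;\nu)}\prod\limits_{\Lambda_1}g_{\alpha,n}(\mu)^{m(\lambda,\mu-n\alpha;\nu)}}{\prod\limits_{\alpha,n}g_{\alpha,n}(\nu+n\alpha)^{m(\lambda,\mu;\nu+n\alpha)}}.
\end{equation}
\end{definition}

Only finitely many exponents in \eqref{Mdef} are nonzero. For $I_0=I_1=I$ the sum \eqref{mdef} is Steinberg's formula, so that the exponents are tensor product multiplicities up to sign.

\begin{theorem}[Determinant]\label{det}
Assume \eqref{assume}. For small $s$ the space $H(s)$ has dimension $m.$ When the free coordinates are generic, this is also the dimension of the space of singular vectors of weight $\nu$ in $V_\lambda\otimes V_\mu.$ The Selberg matrix induces an isomorphism $H(0)\to H(s).$ If the same $m$ words are used as a basis of both spaces, then
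\begin{equation}\label{detformula}
\det\bigl(F_{\lambda,\mu}(s):H(0)\to H(s)\bigr)=r(\cos\pi s)\,\fM(s),
\end{equation}
where $r$ is a rational function that does not depend on the free coordinates and $r(1)=1.$
\end{theorem}

The factor $r$ can be removed by a change of basis in $H(s).$ For multiplicity one this gives the following evaluation.

\begin{theorem}[Selberg integral]\label{selb}
Assume \eqref{assume} and $m=1,$ and let $c_0$ be a nonzero functional on $H(0).$ It extends to a family of admissible chains $c_s,$ with coefficients rational in $\cos\pi s$ and independent of the free coordinates, such that for every word $\bv$
\begin{equation}\label{selbformula}
\int_{c_s}\Phi^s\,\psi_\bv=c_0(\bv)\,\fM(s).
\end{equation}
\end{theorem}

\begin{theorem}[Mukhin--Varchenko conjecture]\label{mv}
In Theorem \ref{selb} one can take $c_0(\bu)\geq0$ for all words. For every symmetric polynomial $p$ and small $s,$
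\begin{equation}\label{mvformula}
\int_{c_s}\Phi^s\,p=Q_p(s)\,\fM(s),
\end{equation}
where the integral converges absolutely and $Q_p$ is a rational function of $s$ and the free coordinates. Moreover, $Q_1(0)>0.$
\end{theorem}

Every linear factor of $Q_1(s)$ is a ratio of two gamma functions. Hence $\int_{c_s}\Phi^s,$ as a function of $s,$ is a nonzero constant times a finite product of gamma functions and their reciprocals.

We give two checks of \eqref{Mdef}. Let $\mathfrak{g}=\mathfrak{sl}_2,$ $I_0=I_1=\emptyset,$ $\beta=k\alpha_1,$ $x=-s\lambda_1,$ $y=-s\mu_1.$ Then
\begin{equation}
\fM(s)=\prod_{j=0}^{k-1}\frac{\Gamma(1+x+js)\,\Gamma(1+y+js)\,\Gamma(1-s)}{\Gamma(1+x+y+(k+j-1)s)\,\Gamma(1-(j+1)s)}.
\end{equation}
By the reflection formula, \eqref{selbformula} with $c_s(f_1^k)=[k]_1!$ is \eqref{Selberg}. Next let $\mathfrak{g}=\mathfrak{sl}_3,$ $I_0=\emptyset,$ $I_1=\{1\},$ $\mu_1=0,$ $\beta=\alpha_1+\alpha_2.$ The chain is the simplex $0<t_1<t_2<1.$ With $X=x_1+x_2-s,$
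\begin{equation}
\fM(s)=\frac{\Gamma(1+x_1)\Gamma(1-s)}{\Gamma(1+x_1-s)}\,\frac{\Gamma(1+X)\Gamma(1+y_2)}{\Gamma(1+X+y_2)}.
\end{equation}
The substitution $t_1=t_2\tau$ reduces the integral to beta integrals and gives the same value.

\section{Applications to Dual Representations and the Complex Selberg Integral}
\noindent
In this section $I_0=I_1=I.$ Let $\lambda^*$ be the highest weight of the dual of $V_\lambda.$ By Schur's lemma the trivial representation occurs exactly once in $V_\lambda\otimes V_{\lambda^*},$ so that every irreducible representation has a Selberg integral attached to it. Its value is a gamma function analogue of the Weyl dimension formula.

\begin{corollary}[Dual representations]\label{dual}
Let $\mu=\lambda^*,$ $\nu=0,$ and $\lambda+\lambda^*=\sum k_i\alpha_i.$ Then $m=1$ and
\begin{equation}\label{dualformula}
\fM(s)=\prod_{i\in I}\Gamma(1-sd_i)^{k_i}\prod_{\alpha>0}\frac{\Gamma\bigl(1-s(\rho,\alpha)\bigr)}{\Gamma\bigl(1-s(\lambda+\rho,\alpha)\bigr)}.
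\end{equation}
\end{corollary}

For example, take the seven-dimensional representation of $G_2,$ with $\alpha_1$ short. The chain is a multiple of the six-dimensional simplex with word $f_1f_2f_1f_1f_2f_1,$ and
\begin{equation}
\fM(s)=\frac{\Gamma(1-s)^5\,\Gamma(1-3s)^2\,\Gamma(1-4s)\,\Gamma(1-6s)}{\Gamma(1-2s)\,\Gamma(1-7s)\,\Gamma(1-12s)}.
\end{equation}

The Selberg integral over $\mathbb{C}^N$ was evaluated by Dotsenko and Fateev \cite{DF} and Aomoto \cite{Aom}, and a family of $\mathfrak{sl}_n$ analogues by Fateev and Litvinov \cite{FL}. The next theorem gives such a formula for every component of multiplicity one. The factor $r$ does not enter it.

\begin{theorem}[Complex Selberg integral]\label{complex}
Suppose that $V_\nu$ occurs exactly once in $V_\lambda\otimes V_\mu.$ Let $c_0$ be a nonzero real functional on $H(0)$ and let $\omega=\sum_v c_0(\bv)\varphi^*_v,$ the sum being over all orderings. For small $s<0,$
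\begin{equation}\label{complexformula}
\int_{\mathbb{C}^N}\Phi^{2s}\,|\omega|^2\,d^{2N}t=\pi^N B(\omega,\omega)\,\frac{\fM(s)}{\fM(-s)}.
\end{equation}
The integral converges. The sum \eqref{Bdef} for $B(\omega,\omega)$ is taken over the points with $\Res_p\omega\neq0$ and equals a positive constant times $(-s)^{-N}.$
\end{theorem}

\section{Proofs}
\noindent
We start with general exponents and introduce the companion of the Selberg matrix. The involution $t\mapsto t/(t-1)$ maps $D_u^*$ to a system $C_u$ of nested loops. They start and end at 1, where their directions are distinct, and go counterclockwise around 0, with $t_{u_1}$ innermost. Define the Morris matrix by
\begin{equation}
E(u,v)\triangleq\frac{1}{(2\pi i)^N}\int_{C_u}U\varphi_v,
\end{equation}
using the branch of $U$ that is given by absolute values when $t_{u_N}<\cdots<t_{u_1}<0.$ We write $E[x,y]$ and $F[x,y]$ to display the exponents at 0 and 1. A bar means that all the exponents, including the $s_{ab},$ change sign. Let $\iota$ denote the reversal of orderings or words, and let $\mathbb{N}=\{1,2,\cdots\}.$

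The identities in the next lemma are versions of known ones, see \cite{Vbook}, \cite{BDSV}, \cite{MSS}. We give a proof because we need the exact location of the poles.

\begin{lemma}[Main lemma]\label{mainlemma}
The matrices $E$ and $F$ are meromorphic in the exponents, holomorphic near the origin, and equal to the identity there. The poles of $E$ lie on the hyperplanes $y_S\in-\mathbb{N}.$ The poles of $F$ lie on the hyperplanes where $x_S,$ $y_S,$ or $s_S$ belongs to $-\mathbb{N}.$ If all $\Re(y_S)>-1,$ then $E$ is entire of exponential type in $x.$ Finally,
\begin{align}
\tK F&=EK,\label{id1}\\
F[x,y]^{-1}&=\overline{E}[x,z]^T,\label{id2}\\
F[y,x]&=\iota\,F[x,y]\,\iota.\label{id3}
\end{align}
\end{lemma}

\begin{proof}
On $C_u$ the integrand is singular only when some of the variables approach 1, and there $|t_a-t_b|$ is comparable to $\max(|1-t_a|,|1-t_b|).$ Split the integral into sectors according to the order of the distances $|1-t_a|,$ and use the ratios of consecutive distances as coordinates. At most $|S|-1$ factors of $\varphi_v$ are singular when the points of $S$ approach 1. Hence the coordinate that scales $S$ enters with the exponent $y_S$ plus a nonnegative integer, and the rest of the integrand is smooth. This gives convergence for $\Re(y_S)>-1$ and the stated poles of $E.$ Since $\log t_a$ is bounded on $C_u,$ the matrix $E$ has exponential type in $x.$ At the origin we integrate over $t_{u_1},t_{u_2},\cdots$ in turn by residues and find $E(u,v)=\delta_{uv}.$

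Let $Z(u,v)=\int_{D_u}U\varphi_v.$ The closure of $D_u$ in $\overline{\mathcal{M}}_{0,N+3}$ is a manifold with corners that misses the divisors at $\infty.$ Therefore $Z$ has at most simple poles, located where $x_S,$ $y_S,$ or $s_S$ is a nonpositive integer. We claim that
\begin{equation}\label{ZK}
F=ZK,\qquad E=\tK Z.
\end{equation}
Let $v'$ be an ordering of all the indices but $a.$ By telescoping, $\varphi_{v'}/(t_a-t_b)$ is the sum of the $\varphi_v$ over all insertions of $a$ into $v'$ after $b,$ and $\varphi_{v'}/t_a$ is the sum over all insertions. Induction on $N$ gives $\psi_u=\sum_vK(u,v)\varphi_v,$ which is the first identity since $K$ is symmetric. For the second, take exponents with large real parts and collapse the loops onto $[0,1],$ beginning with the innermost. The two sides of the loop of $t_a$ contribute $e^{i\pi e}-e^{-i\pi e},$ where $e=x_a+\sum_b s_{ab}$ and $b$ runs over the inner variables with $t_b<t_a.$ On the simplex $D_v$ this $e$ is $e_a(u,v),$ as required.

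Now put $G(u,v)=(2\pi i)^{-N}\int_{D^*_u}U^{-1}\varphi^*_v.$ The substitution $t\mapsto t/(t-1)$ interchanges the forms $\varphi_v$ and $\varphi_v^*$ and the exponents $y$ and $z.$ Thus $G=\overline{E}[x,z].$ By \eqref{riemann}, the matrix $G^TZ$ is homogeneous of degree $-N.$ Scale all the exponents to zero in the identity
\begin{equation}
\tK\,(G^T)^{-1}\,(G^TZ)=E.
\end{equation}
Since $G$ and $E$ tend to the identity and the leading term of $\tK$ is $K,$ we obtain $KG^TZ=1.$ Hence $G^TF=G^TZK=1,$ which is \eqref{id2}. It follows that $F$ is holomorphic near the origin and equals the identity there. In particular, the hyperplanes through the origin are not poles of $F.$ Equation \eqref{id1} follows from \eqref{ZK}. Finally, $t\mapsto1-t$ reverses the orderings in both $D_u^*$ and $\varphi_v^*,$ up to a change of $b_k,\vartheta_k$ that does not affect the integral. Hence $G[y,x]=\iota G[x,y]\iota,$ and \eqref{id3} follows.
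\end{proof}

\begin{lemma}[Singular vectors]\label{embed}
Suppose that $n=\lambda_i+1\in\mathbb{N}.$ For every word $\bv$ and small $s,$
\begin{equation}\label{embedformula}
F_{\lambda,\mu}(f_i^n\bv)=k_{i,n}\,f_i^n\,F_{\sigma_i\cdot\lambda,\mu}(\bv),\qquad k_{i,n}\triangleq\frac{n!}{[n]_i!}\,\frac{\Gamma(1-sd_i)^n}{\Gamma(1-snd_i)}.
\end{equation}
Similarly, $F_{\lambda,\mu}(\bv f_i^n)=k_{i,n}\,F_{\lambda,\sigma_i\cdot\mu}(\bv)\,f_i^n$ if $n=\mu_i+1\in\mathbb{N}.$
\end{lemma}

\begin{proof}
We let the exponents be small and depend only on the types of the variables, but do not impose \eqref{special}. Let $x,y,2g$ be the values of $x_a,y_a,s_{ab}$ for variables of type $i.$ For a set $S$ of $n$ such variables, $x_S=\varepsilon\triangleq n(x+(n-1)g).$ The exponents of the lemma lie on the hyperplane $\varepsilon=0.$ Since $F$ is holomorphic, it is enough to work at a generic point of this hyperplane, where no other boundary exponent vanishes.

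First let $\beta=n\alpha_i,$ so that $\fF_\beta$ is one-dimensional. Then $\sum_v\varphi_v=1/\prod t_a$ and $K=n!\prod_{j=0}^{n-1}(x+jg).$ By \eqref{Selberg}, the value of $F$ at $\varepsilon=0$ is
\begin{equation}
k=\prod_{j=0}^{n-1}\frac{\Gamma(1-jg)\,\Gamma(1+(j+1)g)}{\Gamma(1+g)}.
\end{equation}
For $g=sd_i$ this equals $k_{i,n}$ by the reflection formula. The residue of $Z=F/K$ in $\varepsilon$ is $k\varrho,$ where $\varrho\neq0$ is the residue of $1/K.$

For general $\beta,$ the integral $Z(u,v)$ has a pole at $x_S=0$ only if $S$ is an initial segment of both $u$ and $v.$ Indeed, the divisor must bound $D_u$ and be a pole of $\varphi_v.$ When the variables in $S$ are scaled to zero, the integrand splits into the integrand for $S$ and the integrand for its complement, in which $x_b$ is replaced by $x_b+\sum_{a\in S}s_{ab}.$ Under \eqref{special} this replaces $\lambda$ by $\sigma_i\cdot\lambda.$ Denote the matrices of the complement by primes, and let $T:\fF_{\beta-n\alpha_i}\to\fF_\beta$ be left multiplication by $f_i^n.$ Then $\Res Z=k\varrho\,TZ'T^T,$ that is,
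\begin{equation}\label{resid}
F\,\Res K^{-1}=k\varrho\;TF'K'^{-1}T^T.
\end{equation}
Scaling the exponents to zero gives $\Res K^{-1}=\varrho\,TK'^{-1}T^T.$ We substitute this in \eqref{resid}. As $K'^{-1}T^T$ is onto, $FT=kTF'.$ The second statement follows by \eqref{id3}.
\end{proof}

By \eqref{id1}, $F$ maps $\ker K$ into $\ker\tK.$ For generic $\lambda$ and irrational $s$ these kernels are $\fJ_\beta(0)$ and $\fJ_\beta(s),$ by Theorem \ref{shap}. By continuity, $F_{\lambda,\mu}(s)$ induces a map $A_\beta(0)\to A_\beta(s)$ wherever it is defined. The two ideals have equal dimensions, so $F^{-1}$ induces a map in the opposite direction. Let $\Delta_\beta(\lambda,\mu;s)$ be the determinant of $A_\beta(0)\to A_\beta(s)$ in the fixed basis of words.

\begin{lemma}[Verma modules]\label{verma}
There is a function $C_\beta(s),$ holomorphic near $0$ and independent of $\lambda$ and $\mu,$ such that $C_\beta(0)=1$ and
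\begin{equation}\label{vermaformula}
\Delta_\beta(\lambda,\mu;s)=C_\beta(s)\prod_{\alpha,n}\Biggl[\frac{\Gamma\bigl(1+\xi_{\alpha,n}(\lambda)\bigr)\,\Gamma\bigl(1+\xi_{\alpha,n}(\mu)\bigr)}{\Gamma\bigl(1-\xi_{\alpha,n}(\kappa)\bigr)}\Biggr]^{P(\beta-n\alpha)}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a small irrational $s$ and regard $\Delta_\beta$ as a meromorphic function of $(\lambda,\mu).$ Equations \eqref{id1} and \eqref{id2} give
\begin{equation}
F_{\lambda,\kappa}(-s)^T\,\tK\,F_{\lambda,\mu}(s)=K.
\end{equation}
Since $A(-s)=A(s),$ Theorem \ref{shap} yields the reflection identity
\begin{equation}\label{reflection}
\Delta_\beta(\lambda,\mu;s)\,\Delta_\beta(\lambda,\kappa;-s)={\rm const}\prod_{\alpha,n}\Bigl[\frac{\pi\xi_{\alpha,n}(\lambda)}{\sin\pi\xi_{\alpha,n}(\lambda)}\Bigr]^{P(\beta-n\alpha)}.
\end{equation}
The involution $\iota$ acts on $A_\beta(s)$ with a determinant that does not depend on $s.$ Hence $\Delta_\beta$ is symmetric in $\lambda$ and $\mu$ by \eqref{id3}.

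We now split \eqref{reflection}. If $\gamma=\sum_{a\in S}\alpha(a),$ then
\begin{equation}\label{xS}
x_S=s\bigl((\gamma,\gamma)/2-(\lambda+\rho,\gamma)\bigr),
\end{equation}
and $y_S,$ $z_S,$ $s_S$ are given by the same formula with $\mu,$ $\kappa,$ $0$ in place of $\lambda.$ For $\gamma=n\alpha$ we have $x_S=n\xi_{\alpha,n}(\lambda).$ As $s$ is small, no $s_S$ lies in $-\mathbb{N}.$ By Lemma \ref{mainlemma}, the poles of $\Delta_\beta(\lambda,\mu;s)$ lie on the hyperplanes $x_S\in-\mathbb{N}$ and $y_S\in-\mathbb{N},$ and its zeros lie on $z_S\in\mathbb{N}.$ Likewise, the poles of $\Delta_\beta(\lambda,\kappa;-s)$ lie on $x_S\in\mathbb{N}$ and $z_S\in\mathbb{N},$ and its zeros lie on $y_S\in-\mathbb{N}.$

A hyperplane $x_S\in-\mathbb{N}$ cannot coincide with a hyperplane $x_{S'}\in\mathbb{N},$ because $s$ is irrational. Hence, along the hyperplanes that involve $\lambda$ alone, the first factor in \eqref{reflection} has exactly the poles of $\prod\Gamma(1+\xi_{\alpha,n}(\lambda))^{P(\beta-n\alpha)}.$ Its poles in $\mu$ follow by symmetry. This conclusion, applied with $-s,$ gives the poles of the second factor in $\kappa.$ By \eqref{reflection} they are the zeros of the first factor. Therefore the quotient of $\Delta_\beta(\lambda,\mu;s)$ by the product in \eqref{vermaformula} is an entire function $h_s(\lambda,\mu)$ without zeros.

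Fix $\kappa$ such that all $\Re(z_S)<1.$ By \eqref{id2}, $1/\Delta_\beta$ is a polynomial in the entries of $\overline{E}[x,z],$ so that it has exponential type in $\lambda.$ The reciprocal gamma function has order one. Thus $h_s$ has order at most one on every complex line with $\kappa$ fixed, and by Hadamard's theorem $\log h_s$ is affine in $\lambda.$ It is invariant under $\lambda\mapsto\mu=\beta-2\rho-\kappa-\lambda,$ so that its linear part vanishes. By analytic continuation $h_s$ is a function of $\kappa$ alone. Now \eqref{reflection} says that this function of $\kappa,$ multiplied by a function of $\mu,$ is constant. Since $\kappa$ and $\mu$ are independent, $h_s$ is constant.

For fixed $\lambda,\mu$ both $\Delta_\beta$ and the product are holomorphic near $s=0$ and equal 1 there. Hence the identity extends to all small $s.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
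\emph{Step 1: a resolution of $H(s).$} For $w\in W_0$ choose a reduced expression $w=\sigma_{j_l}\cdots\sigma_{j_1}$ and put
\begin{equation}
\theta_w\triangleq f_{j_1}^{n_1}\cdots f_{j_l}^{n_l},\qquad n_k\triangleq\bigl(\sigma_{j_{k-1}}\cdots\sigma_{j_1}(\lambda+\rho),\alpha_{j_k}^\vee\bigr).
\end{equation}
Applied to the highest weight vector, $\theta_w$ generates $M_{w\cdot\lambda}.$ The pairs $(n_k,d_{j_k})$ are the pairs $((\lambda+\rho,\alpha^\vee),d_\alpha)$ with $\alpha\in\Inv(w)\triangleq\{\alpha>0:w\alpha<0\}.$ For $w'\in W_1$ let $\theta'_{w'}$ be the reversal of the corresponding word for $\mu.$ Put
\begin{equation}
\beta_{ww'}\triangleq w\cdot\lambda+w'\cdot\mu-\nu,\qquad Y_{ww'}(s)\triangleq\theta_w\,A_{\beta_{ww'}}(s)\,\theta'_{w'}\subset A_\beta(s).
\end{equation}
These objects do not depend on the free coordinates.

Suppose for the moment that the free coordinates are generic. By \eqref{assume}, no $(\nu+\rho,\alpha^\vee)$ is a negative integer. The tensor product of the two resolutions in Theorem \ref{bgg} resolves $V_\lambda\otimes V_\mu.$ All the modules $V$ involved have finite-dimensional weight spaces and weights bounded above, so their components with the central character of $M_\nu$ belong to $\mathcal{O}.$ The space $(V/\mathfrak{n}_-V)_\nu$ is dual to ${\rm Hom}(V,M_\nu^\vee).$ By Theorem \ref{bgg} it is an exact functor of $V.$ Its dimension and the dimension of the space ${\rm Hom}(M_\nu,V)$ of singular vectors both equal the composition multiplicity of the irreducible module of highest weight $\nu.$

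Letting words act on the first tensor factor identifies this functor on $M_\lambda\otimes M_\mu$ with $A_\beta(0).$ A word acting on the second factor then becomes right multiplication by the reversed word, up to sign. Since $A(0)$ is a domain, the value of the functor on $M_{w\cdot\lambda}\otimes M_{w'\cdot\mu}$ is mapped isomorphically onto $Y_{ww'}(0).$ We obtain a resolution of $H(0)$ by direct sums of the $Y_{ww'}(0),$ in which $Y_{ww'}(0)$ has degree equal to the sum of the lengths of $w$ and $w',$ and the differentials are signed sums of inclusions. Its Euler characteristic is $m.$ This resolution does not involve the free coordinates, which may now be arbitrary.

For small $s$ the map $F_{\lambda,\mu}(s):A_\beta(0)\to A_\beta(s)$ is invertible. Repeated use of Lemma \ref{embed} gives
\begin{equation}\label{iterate}
F_{\lambda,\mu}(\theta_w\bv\,\theta'_{w'})=k_wk'_{w'}\;\theta_w\,F_{w\cdot\lambda,w'\cdot\mu}(\bv)\,\theta'_{w'},
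\end{equation}
where $k_w=k_{j_1,n_1}\cdots k_{j_l,n_l}$ and $k'_{w'}$ is defined in the same way. Thus $F_{\lambda,\mu}$ maps each $Y_{ww'}(0)$ onto $Y_{ww'}(s).$ It therefore carries our resolution isomorphically to a resolution of $H(s)$ by the $Y_{ww'}(s),$ with the same signed inclusions. This proves the statements about dimensions and the isomorphism.

\emph{Step 2: the alternating sum.} Write $\lgm{a}\triangleq\log\Gamma(1-sa).$ We use $\equiv$ for equality modulo the logarithm of a rational function of $\cos\pi s$ that does not depend on the free coordinates. For nonzero integers $a$ and $b,$ the reflection formula gives
\begin{equation}\label{sines}
\lgm{a}+\lgm{-a}\equiv\lgm{b}+\lgm{-b}.
\end{equation}
Equip $Y_{ww'}(s)$ with the basis obtained from the fixed words of $A_{\beta_{ww'}}.$ The matrices of the differentials, and of the projection onto $H(s),$ are rational in $\cos\pi s.$ Hence so is the torsion of the resolution. The multiplicativity of determinants in exact sequences and \eqref{iterate} give
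\begin{equation}\label{euler}
\log\det F|_{H}\equiv\sum_{w,w'}(-1)^w(-1)^{w'}\Bigl[\log\Delta_{\beta_{ww'}}(w\cdot\lambda,w'\cdot\mu;s)+P(\beta_{ww'})\log(k_wk'_{w'})\Bigr].
\end{equation}
Let $L$ be the additive function on the root lattice with $L(\alpha_i)=\lgm{d_i},$ and let $\ell_{\alpha,n}=\log g_{\alpha,n}.$ Then
\begin{equation}\label{logk}
\log k_w\equiv L(\lambda-w\cdot\lambda)-\sum_{\alpha\in\Inv(w)}\lgm{(\lambda+\rho,\alpha)},
\end{equation}
and Lemma \ref{verma} can be written as
\begin{equation}\label{logverma}
\log\Delta_\beta=\epsilon_\beta+P(\beta)L(\beta)+\sum_{\alpha,n}P(\beta-n\alpha)\bigl[\ell_{\alpha,n}(\lambda)+\ell_{\alpha,n}(\mu)-\ell_{\alpha,n}(\nu+n\alpha)\bigr],
\end{equation}
where $\epsilon_\beta=\epsilon_\beta(s)$ does not depend on $\lambda$ or $\mu.$ We have $\epsilon_0=0,$ and we put $\epsilon_\beta=0$ when $P(\beta)=0.$

Substitute \eqref{logk} and \eqref{logverma} in \eqref{euler}. The terms containing $L$ add up to $mL(\beta).$ The weight $\nu$ is the same for all $w,w',$ so the terms containing it give the denominator of \eqref{Mdef}. The terms containing $\lambda$ are
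\begin{equation}\label{lambdapart}
\sum_{w\in W_0}(-1)^w\Bigl[\sum_{\alpha,n}\ell_{\alpha,n}(w\cdot\lambda)\,p(w\cdot\lambda-n\alpha)-p(w\cdot\lambda)\sum_{\alpha\in\Inv(w)}\lgm{(\lambda+\rho,\alpha)}\Bigr],
\end{equation}
where $p(\eta)=\sum_{w'}(-1)^{w'}P(\eta+w'\cdot\mu-\nu).$ We claim that \eqref{lambdapart} is equivalent to
\begin{equation}\label{claim}
\sum_{\Lambda_0}\ell_{\alpha,n}(\lambda)\sum_{w\in W_0}(-1)^wp\bigl(w\cdot(\lambda-n\alpha)\bigr)=\sum_{\Lambda_0}\ell_{\alpha,n}(\lambda)\,m(\lambda-n\alpha,\mu;\nu).
\end{equation}
The positive roots outside the span of the $\alpha_i,$ $i\in I_0,$ are permuted by $W_0,$ and $\ell_{w\alpha,n}(w\cdot\lambda)=\ell_{\alpha,n}(\lambda).$ Hence their contributions to \eqref{lambdapart} and \eqref{claim} agree.

Let $\alpha$ be a positive root in this span, with reflection $\sigma_\alpha,$ and put $l=(\lambda+\rho,\alpha^\vee)$ and $d=d_\alpha.$ For each $w\in W_0$ with $w\alpha>0,$ group together the terms of the first sum in \eqref{lambdapart} that belong to $w$ or $w\sigma_\alpha$ and the root $w\alpha,$ and the term of the second sum that belongs to $w\sigma_\alpha$ and $\alpha.$ As $\alpha$ and $w$ vary, each remaining term is counted once. Since $(w\sigma_\alpha)\cdot\lambda=w\cdot(\lambda-l\alpha),$ the coefficient of $(-1)^wp(w\cdot(\lambda-n\alpha))$ in this group is
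\begin{equation}
\lgm{d(l-n)}-\lgm{dn}+
\begin{cases}
0,&n<l,\\
\lgm{dl},&n=l,\\
\lgm{d(n-l)}-\lgm{-dn},&n>l.
\end{cases}
\end{equation}
It is zero for $n=l,$ is equivalent to zero for $n>l$ by \eqref{sines}, and equals $\ell_{\alpha,n}(\lambda)$ for $n<l.$ The surviving summand vanishes at $n=l/2$ and is unchanged by $(w,n)\mapsto(w\sigma_\alpha,l-n).$ We may therefore sum over all $w\in W_0$ and $n<l/2$ instead, which proves the claim. The terms containing $\mu$ are treated in the same way. Hence
\begin{equation}\label{almost}
\log\det F|_H\equiv\log\fM(s)+\sum_{w,w'}(-1)^w(-1)^{w'}\epsilon_{\beta_{ww'}}.
\end{equation}

\emph{Step 3: the constants.} Apply \eqref{almost} with $I_0=I,$ $\lambda=0,$ $I_1=\emptyset,$ and any $\beta\neq0.$ Then $H(s)=0,$ so the left-hand side vanishes. We show that $\fM=1$ in this case. For $0<n<(\rho,\alpha^\vee)$ the integral weight $\rho-n\alpha$ is shorter than $\rho$ and is therefore fixed by a reflection. Thus $m(-n\alpha,\mu;\nu)=0.$ By the Weyl denominator formula, $m(0,\zeta;\eta)=\delta_{\zeta\eta}.$ So the only possible factors in \eqref{Mdef} occur for $\beta=n\alpha.$ They are $g_{\alpha,n}(\mu)$ in the numerator and $g_{\alpha,n}(\nu+n\alpha)=g_{\alpha,n}(\mu)$ in the denominator, and they cancel. We conclude that
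\begin{equation}
\sum_{w\in W}(-1)^w\epsilon_{\beta+w\cdot0}\equiv0.
\end{equation}
Induction on the height of $\beta$ gives $\epsilon_\beta\equiv0$ for all $\beta,$ so that \eqref{almost} becomes \eqref{detformula}. Setting $s=0$ gives $r(1)=1.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{selb}]
Choose a word $\bv_0$ that spans $H(0).$ Let $c_s$ be the functional on $H(s)$ with $c_s(\bv_0)=c_0(\bv_0)/r(\cos\pi s).$ Its values on words are rational in $\cos\pi s.$ The functional $\bv\mapsto c_s(F\bv)$ factors through $H(0)$ and so is a multiple of $c_0.$ By \eqref{detformula} the multiple is $\fM(s).$
\end{proof}

\begin{proof}[Proof of Theorem \ref{mv}]
By Theorem \ref{klr}, the dual of $H(0)$ is an intersection of subspaces spanned by subsets of one basis. Being one-dimensional, it is spanned by a single basis element, which we take for $c_0.$

For general exponents let $Z_p$ be the vector with entries $\int_{D_u}Up.$ These integrals converge and are holomorphic near the origin. As $F$ is invertible, the $N!$ forms $\psi_v$ are independent in twisted cohomology, and by Theorem \ref{period} they are a basis over the rational functions of the exponents. Expanding $p\,dt$ in this basis gives $Z_p=F\mathbf{q}$ with a rational vector $\mathbf{q}.$ Since $\mathbf{q}=F^{-1}Z_p$ is holomorphic at the origin, we may impose \eqref{special}, after which $\mathbf{q}$ belongs to $\fF_\beta.$ By Theorem \ref{selb},
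\begin{equation}
\int_{c_s}\Phi^sp=c_s(F\mathbf{q})=c_0(\mathbf{q})\,\fM(s),
\end{equation}
so that $Q_p=c_0(\mathbf{q}).$ Finally, $Q_1(0)=\sum_\bu c_0(\bu)/N!>0.$
\end{proof}

\begin{proof}[Proof of Corollary \ref{dual}]
Let $\chi_\eta$ be given by the Weyl character formula for any integral weight $\eta.$ Then $m(\eta,\zeta;\nu)$ is the scalar product of $\chi_\eta\chi_\zeta$ with $\chi_\nu,$ and it is skew under the shifted action of $W$ in each argument. In particular, $m(\eta,\lambda^*;0)$ equals $(-1)^w$ if $\eta=w\cdot\lambda$ and vanishes if there is no such $w.$ Comparing the lengths of $\lambda+\rho+n\alpha$ and $\lambda+\rho,$ we find that for any root $\alpha$ and $n\geq1$
\begin{equation}\label{mdual}
m(\lambda+n\alpha,\lambda^*;0)=\begin{cases}-1,&n=-(\lambda+\rho,\alpha^\vee),\\0,&\text{otherwise}.\end{cases}
\end{equation}
Hence the product over $\Lambda_0$ in \eqref{Mdef} is trivial, and by symmetry so is the product over $\Lambda_1.$

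Put $\widetilde m(\eta)=m(\lambda,\lambda^*;\eta).$ Let $\alpha>0$ and $h=(\rho,\alpha^\vee).$ Skewness gives $\widetilde m(n\alpha)=-\widetilde m(-(h+n)\alpha)$ and $\widetilde m(-h\alpha)=-1.$ As in Step 3 above, $\widetilde m(-n\alpha)=0$ for $0<n<h.$ Therefore
\begin{align}
\log\fM-L(\beta)&=\sum_{\alpha>0}\sum_{n}\bigl(\lgm{nd_\alpha}-\lgm{(\rho,\alpha)+nd_\alpha}\bigr)\,\widetilde m(n\alpha)\nonumber\\
&=\sum_{\alpha>0}\lgm{(\rho,\alpha)}+\sum_{\text{all roots }\alpha}\;\sum_{n}\lgm{nd_\alpha}\,\widetilde m(n\alpha).
\end{align}
Summing over all roots of a given length, we have $\sum_\alpha\chi_{\eta+n\alpha}=\chi_\eta\sum_\alpha e^{n\alpha},$ and multiplication by $\sum_\alpha e^{n\alpha}$ is self-adjoint. Thus $\widetilde m(n\alpha)$ may be replaced by $m(\lambda+n\alpha,\lambda^*;0)$ in the last sum. By \eqref{mdual} that sum equals $-\sum_{\alpha>0}\lgm{(\lambda+\rho,\alpha)}.$
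\end{proof}

\begin{lemma}[Convergence]\label{conv}
Let $I_0=I_1=I$ and let $s<0$ be small. For any functional $c$ on $H(0),$ the form $\sum_vc(\bv)\varphi_v^*$ has poles only on boundary divisors whose exponents are positive. Moreover, $\Phi^s\psi_\bv$ is absolutely integrable on each $D_u,$ and its integral over an admissible chain agrees with the value defined by analytic continuation.
\end{lemma}

\begin{proof}
The form $\varphi^*_v$ has no poles on the divisors at $\infty.$ Let $\gamma=\sum_{a\in S}\alpha(a).$ The residue for the collision of $S$ with 0 involves only the orderings that begin with $S.$ The functional $c$ vanishes on their words unless $\lambda-\gamma$ is a weight of $V_\lambda.$ In that case $|\lambda-\gamma+\rho|<|\lambda+\rho|,$ so that $x_S>0$ by \eqref{xS}. The collision with 1 is symmetric to this one.

The residue for the collision of the points of $S$ with each other involves only the orderings in which $S$ is consecutive. Their sum over the internal orderings $v$ of $S$ contains the factor $\sum_v\bv/\prod_j(t_{v_{j+1}}-t_{v_j}).$ This is a Lie polynomial in the letters by Ree's theorem, because its coefficients sum to zero over every nontrivial shuffle. Hence it vanishes in $A(0)$ unless $\gamma$ is a root. In that case $\gamma$ is not simple and $s_S=sd_\gamma(1-(\rho,\gamma^\vee))>0.$ This proves the first statement.

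The functional $K(\cdot,\bv)$ vanishes on $\fJ(0)$ and on the words beginning with $f_i^{\lambda_i+1},$ and the forms $\varphi_v$ have no poles on the divisors at 1. The same argument shows that $\psi_\bv$ has poles on the boundary of $D_u$ only where the exponent is positive. The other exponents are small, so the integral converges.

Now hold the vector $\mathbf{k}=K\bv$ fixed and vary the exponents. The vector of convergent integrals is the value of $Z\mathbf{k}$ at \eqref{special}. By \eqref{ZK} and \eqref{id1}, it differs from $F\bv$ by an element of $\ker\tK=F(\ker K).$ As $V_\lambda$ is irreducible, $\ker K$ maps to zero in $H(0).$ By Theorem \ref{det}, the difference maps to zero in $H(s).$
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
Keep $\omega$ fixed and vary the real exponents near \eqref{special}. By Lemma \ref{conv}, all the integrals in \eqref{klt} converge and are continuous there, and the sums $B(\omega,\varphi^*_v)$ are continuous as well. Let $\mathbf{b}$ be the vector with entries $B(\omega,\varphi_v^*)$ and $\mathbf{c}$ the vector with entries $c_0(\bv),$ both indexed by orderings. By \eqref{riemann} and the identity $G^TF=1,$
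\begin{equation}
\int_{D_u}U\omega=(F\mathbf{b})_u,\qquad\frac{1}{(2\pi i)^N}\int_{D_u^*}U\omega=\bigl(\mathbf{c}^T\overline{F}^{\,-1}\bigr)_u.
\end{equation}
Hence \eqref{klt} shows that the left-hand side of \eqref{complexformula} equals $\pi^N\mathbf{c}^TF(-s)^{-1}F(s)\mathbf{b}.$

The vector $\mathbf{b}$ is invariant under permutations of variables of the same type. Since $c_{-s}=c_s,$ Theorem \ref{selb} gives
\begin{equation}
c_0\circ F(-s)^{-1}F(s)=\frac{\fM(s)}{\fM(-s)}\,c_0
\end{equation}
on such vectors. As $\mathbf{c}^T\mathbf{b}=B(\omega,\omega),$ we obtain \eqref{complexformula}. Every nonzero term of $B(\omega,\omega)$ is a positive multiple of $(-s)^{-N}$ by Lemma \ref{conv}, and there is at least one such term because the integral is positive.
\end{proof}

\section{Conclusion and Open Questions}
\noindent
We computed, for every simple Lie algebra, the determinant of the Selberg matrix on the multiplicity spaces of a tensor product. The gamma factors came from splitting the quantum Shapovalov determinant, and their exponents from an alternating sum over the Weyl group. For multiplicity one this proves the Mukhin--Varchenko conjecture for finite-dimensional and generalized Verma modules. We also evaluated the complex integral for finite-dimensional modules and simplified the answer for a pair of dual representations.

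Three points are not settled here. First, the normalizing factor $r$ of the chain is determined by finite linear algebra in the proof of Theorem \ref{det}, but we have no closed formula for it. The case of $\mathfrak{sl}_2$ suggests that $c_s$ is an element of the dual canonical basis. Second, we do not know when the rational function $Q_1$ splits into linear factors over the rationals. Third, irreducible highest weight modules that are not generalized Verma modules would require different resolutions.

It is also natural to ask for a continuation in the numbers $k_i$ of variables. For $\mathfrak{sl}_2$ this turns the products of gamma functions into double gamma functions and leads to the Barnes beta distributions of \cite{Ost}. We do not know whether \eqref{dualformula} continues in this way to the Mellin transform of a random vector.

\end{document}
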